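# The distribution of Quicksort to all orders: exact rates of convergence and sharp large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complete asymptotic expansion for the probability that Quicksort uses exactly $k$ comparisons, with a relative error bound valid for every $k$. It follows that the Kolmogorov distance and all Wasserstein distances of finite order to the limit law are asymptotic to explicit constants times $(\log n)/n$. This settles a problem of Fill and Janson. We also prove the right-tail formula predicted by Knessl and Szpankowski, and determine the order of the left tail. Together these results give asymptotic equivalents for large deviation probabilities of Quicksort.

## 1. Introduction

Let $K_n$ be the number of comparisons used by Quicksort on $n$ randomly ordered keys. Put
$$\mu_n=\mathbb EK_n,\qquad N=n+1,\qquad Y_n=(K_n-\mu_n)/N .$$
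Régnier [14] showed that $Y_n$ is a martingale converging to a limit $Y$. Rösler [15] showed that $\psi(t)=\mathbb Ee^{tY}$ is everywhere finite and that
$$Y\overset d=UY'+(1-U)Y''+\tau(U),\qquad \tau(u)=1+2u\log u+2(1-u)\log(1-u). \tag{1}$$
Here $U$ is uniform on $(0,1)$, the variables $Y',Y''$ are copies of $Y$, and all three are independent. Fill and Janson [4] showed that the distribution function $F$ of $Y$ has a bounded, smooth, everywhere positive density $f$.

### Previous results

**Rates.** Let $d_K$ be the Kolmogorov distance and $\ell_p$ the Wasserstein distance. Fill and Janson [5] proved
$$c/n\le d_K(Y_n,Y)\le n^{-1/2+o(1)},\qquad c(\log n)/n\le \ell_p(Y_n,Y)\le C_pn^{-1/2}\quad(p\ge2),$$
and left the true orders open. Neininger and Rüschendorf [13] obtained the order $(\log n)/n$ in the Zolotarev metric $\zeta_3$, which uses smooth test functions. Neininger [12] proved that $Y_n-Y$ is asymptotically normal with variance $2(\log n)/n$.

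**Point probabilities.** Bollobás, Fill and Riordan [1] proved a local limit theorem for $K_n$ with absolute error $O(n^{-19/18}\log n)$.

**Tails.** For $x>2e$ let $w=w(x)>1$ solve $2e^w/w=x$. With $\gamma$ denoting Euler's constant, put
$$J(t)=\int_1^t\frac{2e^s}{s}\,ds,\qquad \alpha=2\gamma+2\log2-1,\qquad \Gamma=\Big(2-\frac1{\log 2}\Big)^{-1}.$$
Knessl and Szpankowski [10] derived formula (5) below by non-rigorous methods. Fill and Hung [3] proved
$$\psi(t)\le\exp\big(J(t)-t^2+Ct\big)\qquad(t\ge1), \tag{2}$$
which bounds $1-F(x)$ from above to within a power of $x$ of the prediction. The known lower bound [8] is within a factor $e^{O(x)}$. For the left tail, Janson [8] proved
$$\exp(-e^{\Gamma x+\log\log x+O(1)})\le F(-x)\le\exp(-e^{\Gamma x+O(1)}). \tag{3}$$
Analogues for derivatives are in [2]. Closing this gap is posed as an open problem in [3].

**Large deviations.** McDiarmid and Hayward [11] found logarithmic asymptotics for $\mathbb P(K_n\ge(1+\varepsilon)\mu_n)$. The equivalence $\mathbb P(Y_n>x)\sim\mathbb P(Y>x)$ was known for $x$ up to about $\frac12\log n/\log\log n$ [3].

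### New results

Write
$$\eta=\frac{\log N}{N},\qquad T(x)=\min\{F(x),1-F(x)\},\qquad \Lambda(x)=2+\log\frac1{T(x)} .$$

**Theorem 1 (complete local expansion).** There are real-analytic functions $f_{r,l}$, $0\le l\le r$, with the following property. For each $m\ge0$ there are $B,C$ such that, for all $n\ge1$ and $k\in\mathbb Z$, with $x=(k-\mu_n)/N$,
$$\Big|N\,\mathbb P(K_n=k)-\sum_{r=0}^m\sum_{l=0}^r\frac{\log^lN}{N^r}f_{r,l}(x)\Big|\le C\eta^{m+1}f(x)\Lambda(x)^B .$$
Each derivative of each $f_{r,l}$ is $O(f\Lambda^B)$ for some $B$. Moreover $f_{r,r}=(-1)^rf^{(2r)}/r!$.

The proof gives a recursion for all the coefficients. The leading logarithms sum formally to $e^{-\eta\partial^2}f$. This is $f$ with Neininger's Gaussian of variance $2\eta$ removed by deconvolution.

**Theorem 2 (exact rates).** There is $B$ such that, uniformly in $x\in\mathbb R$,
$$\mathbb P(Y_n\le x)=F(x)-\eta f'(x)+O\big(T(x)\Lambda(x)^B/N\big), \tag{4}$$
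and the same holds for $\mathbb P(Y_n<x)$. For every $1\le p<\infty$,
$$d_K(Y_n,Y)\sim\|f'\|_\infty\frac{\log n}{n},\qquad \ell_p(Y_n,Y)\sim\Big(\int\Big|\frac{f'}{f}\Big|^pf\Big)^{1/p}\frac{\log n}{n}.$$
All these constants are finite and positive.

Normalizing by $n$ instead of $N$ changes the distances by $O(1/n)$, so the same equivalents hold in that convention.

**Theorem 3 (tails).** (a) There is $C_*\in(0,\infty)$ such that, as $x\to\infty$,
$$f(x)\sim\frac{C_*}{w\sqrt x}\exp\big(-xw+J(w)-w^2-\alpha w\big),\qquad 1-F(x)\sim\frac{f(x)}{w}. \tag{5}$$
(b) Each of $F(-x)$, $f(-x)$ and $\sup_{y\le-x}|F^{(j)}(y)|$, for fixed $j$, equals $\exp(-e^{\Gamma x+O(1)})$.

**Corollary 4 (large deviations).** There is $c>0$ such that, uniformly for $-c\log n\le x\le n^c$, the ratios
$$\frac{\mathbb P(Y_n\ge x)}{\mathbb P(Y\ge x)},\qquad\frac{\mathbb P(Y_n\le x)}{\mathbb P(Y\le x)},\qquad\frac{N\,\mathbb P(Y_n=x)}{f(x)}$$
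are $1+O(n^{-1/2})$, the last when $\mu_n+Nx\in\mathbb Z$. In particular, for fixed $\varepsilon>0$ and $x=\varepsilon\mu_n/N$,
$$\mathbb P\big(K_n\ge(1+\varepsilon)\mu_n\big)\sim\frac{C_*}{w^2\sqrt x}\exp\big(-xw+J(w)-w^2-\alpha w\big).$$
For sufficiently small fixed $\varepsilon>0$, we have $-\log\mathbb P(K_n\le(1-\varepsilon)\mu_n)=\Theta(n^{2\Gamma\varepsilon})$.

We do not evaluate $C_*$ or optimize $c$. We make no claim about the finer left-tail formula proposed in [10].

**Conventions.** The positive constants $B,C,c$ may change from line to line and may depend on fixed orders and polynomials. Put $X_N=Y_{N-1}$ and $X_\infty=Y$. Let $\phi_N$ and $\phi$ be the characteristic functions of $X_N$ and $Y$, and let $\mathbb L_N=(\mathbb Z-\mu_{N-1})/N$.

Let $I_x=[x,\infty)$ if $F(x)\ge\frac12$, and $I_x=(-\infty,x]$ otherwise. Thus $\mathbb P(Y\in I_x)=T(x)$. We often use Hölder's inequality
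$$\mathbb E[|\xi|;A]\le\|\xi\|_p\,\mathbb P(A)^{1-1/p} \tag{6}$$
with $p=\Lambda(x)$, for which $T(x)^{1-1/p}\le eT(x)$.

## 2. From test functions to point probabilities

**Lemma 5.** We have $|\phi_N(t)|\le Ce^{-c|t|}$ for all $N$ and $|t|\le\pi N$.

For the limit $\phi$, exponential decay is due to Zacharovas [16].

*Proof.* Fix $\theta\in(0,\pi]$ and put $a_N=|\phi_N(N\theta)|=|\mathbb Ee^{i\theta K_{N-1}}|$. Conditioning on the first pivot gives
$$a_N\le\frac1{N-1}\sum_{j=1}^{N-1}a_ja_{N-j}.$$

Let $r=\lceil4\pi/\theta\rceil\ge4$. There is an absolute $\rho\in(0,1)$ with $a_N\le\rho^2$ for $r\le N\le4r$. To see this, note that $N\theta\in[4\pi,20\pi]$. On this interval $\phi_N\to\phi$ uniformly and $\max|\phi|<1$, which handles all $N\ge N_0$. For $4\le N<N_0$ we have $\theta\in[4\pi/N_0,\pi]$. The bound then holds because $K_n$ takes both values $\binom n2$ and $\binom n2-1$ with positive probability when $n\ge3$.

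Choose $\beta<1$ with $\beta^4\ge\rho$ and $\beta^{-1}+\rho\le2$. We claim that $a_N\le\rho\beta^{N/r}$ for all $N\ge r$. This holds for $N\le4r$.

For $N>4r$, fewer than half the summands have $\min(j,N-j)<r$. By induction these are at most $\rho\beta^{N/r-1}$, and the others are at most $\rho^2\beta^{N/r}$. The average is therefore at most $\rho\beta^{N/r}$, proving the claim.

Hence $a_N\le\beta^{N/r-1}$ for all $N$. Finally, $N/r\ge N\theta/(5\pi)$. ∎

We next construct a test function that approximates evaluation at $x$ and is supported in $I_x$. For $\operatorname{Re}s\ge0$ let
$$\omega(s)=\exp(-s^{1/2}-s^{-1/2}),\qquad\kappa(s)=1-\frac{\int_0^s\omega}{\int_0^\infty\omega}.$$
By Cauchy's theorem, $\omega$ has the same integral along every ray from $0$ in this half-plane. Therefore
$$|\kappa(s)|\le Ce^{-|s|^{1/2}/2},\qquad|1-\kappa(s)|\le Ce^{-|s|^{-1/2}/2}. \tag{7}$$
For $q\ge1$ define
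$$g_{x,q}(y)=\frac1{2\pi}\int_{\mathbb R}e^{it(y-x)}\kappa(\pm it/q)\,dt,$$
with the plus sign if and only if $I_x=[x,\infty)$. Closing the contour in the half-plane where $\kappa$ is analytic shows that $g_{x,q}$ vanishes outside $I_x$. Also $\|g_{x,q}^{(j)}\|_\infty\le C_jq^{j+1}$.

**Lemma 6.** (a) If $|h(t)|\le Ce^{-c|t|}$, then $\int|h(t)|\,|1-\kappa(\pm it/q)|\,dt\le C'e^{-c'q^{1/3}}$.

(b) If $x\in\mathbb L_N$ and $1\le q\le\sqrt N$, then $N\,\mathbb P(X_N=x)=\mathbb Eg_{x,q}(X_N)+O(e^{-cq^{1/3}})$.

*Proof.* Part (a) follows from (7) and $|t|+(q/|t|)^{1/2}\ge q^{1/3}$. For (b), compare
$$N\,\mathbb P(X_N=x)=\frac1{2\pi}\int_{-\pi N}^{\pi N}e^{-itx}\phi_N(t)\,dt,\qquad\mathbb Eg_{x,q}(X_N)=\frac1{2\pi}\int_{\mathbb R}e^{-itx}\phi_N(t)\kappa(\pm it/q)\,dt.$$
On $|t|\le\pi N$ use Lemma 5 and part (a). By (7), the remaining integral is $O(qe^{-c\sqrt{N/q}})=O(qe^{-c\sqrt q})$. ∎

## 3. The expansion for test functions

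We use Jabbour-Hattab's profile martingale [7]. Its connection with Régnier's martingale is exploited in [6], and its derivatives enter the expansions of tree profiles in [9]. The key fact here is that polynomials in its Taylor coefficients form a class closed under conditional expectation. Each step of the argument stays in this class and gains a power of $N$.

### The martingales

The variable $K_{N-1}$ is the internal path length of a random binary search tree with $N$ leaves. The sum of the leaf depths is $K_{N-1}+2(N-1)$. The next tree is obtained by splitting a uniformly chosen leaf, of depth $D_N$.

Let $\mathcal F_N$ be generated by the first $N$ trees, and put $\Pi_N(s)=\mathbb E[e^{sD_N}\mid\mathcal F_N]$. Then
$$(N+1)\Pi_{N+1}(s)=N\Pi_N(s)+(2e^s-1)e^{sD_N},$$
so that
$$c_N(s):=\mathbb Ee^{sD_N}=\prod_{j=2}^N\Big(1+\frac{2(e^s-1)}j\Big).$$
Define power series in $s$ by
$$Z_N(s)=\frac{e^{sD_N}}{c_N(s)},\qquad M_N(s)=\frac{\Pi_N(s)}{c_N(s)}=1+\sum_{k\ge1}M_{N,k}s^k.$$
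Then $M_{N,1}=X_N$, $\mathbb E[Z_N\mid\mathcal F_N]=M_N$, and
$$\Delta M_N(s):=M_{N+1}(s)-M_N(s)=\frac{2e^s-1}{N-1+2e^s}\big(Z_N(s)-M_N(s)\big). \tag{8}$$
Thus every $M_{N,k}$ is a martingale in $N$.

Since $\mathbb Ee^{D_N}\le N^4$, we have $\|D_N\|_p\le Cp\log(N+1)$ for $p\ge2$. Each coefficient of $\log c_N(s)$ is $O(\log(N+1))$. So the $k$th coefficients of $Z_N$ and $M_N$ have $L^p$ norm at most $C_k(p\log(N+1))^k$. By (8) and Burkholder's inequality, whose constant is $O(p)$,
$$\|\Delta M_{N,k}\|_p\le C_k\frac{(p\log(N+1))^k}{N},\qquad\sup_N\|M_{N,k}\|_p\le C_kp^{k+1}. \tag{9}$$
Hence $\mathbf M_N=(M_{N,k})_{k\ge1}$ converges coordinatewise to a limit $\mathbf M_\infty$, almost surely and in every $L^p$.

Call a sequence *regular* if it has a complete asymptotic expansion in nonnegative integer powers of $1/N$. We use real polynomials in variables $z,L,y_1,y_2,\dots$, with *weights*
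$$\operatorname{wt}(z)=-1,\qquad\operatorname{wt}(L)=2,\qquad\operatorname{wt}(y_k)=k.$$
A polynomial has *type* $(\nu,d)$ if each of its monomials has weight at most $\nu$ and degree at most $d$ in $z$.

**Lemma 7.** The quantity $N^j\,\mathbb E[\Delta M_{N,k_1}\cdots\Delta M_{N,k_j}\mid\mathcal F_N]$ is a polynomial in $L=\log N$ and $y=\mathbf M_N$, of weight at most $k_1+\dots+k_j$, with regular coefficients.

*Proof.* For $S\subseteq\{1,\dots,j\}$ write $s_S=\sum_{i\in S}s_i$. By (8), the quantity is the coefficient of $s_1^{k_1}\cdots s_j^{k_j}$ in
$$\prod_{i=1}^j\frac{N(2e^{s_i}-1)}{N-1+2e^{s_i}}\ \sum_S\frac{c_N(s_S)}{\prod_{i\in S}c_N(s_i)}\,M_N(s_S)\prod_{i\notin S}\big(-M_N(s_i)\big).$$
By Euler–Maclaurin summation, $\log c_N(s)-2(e^s-1)\log N$ has regular coefficients. So the ratio of the $c_N$'s is a series with regular coefficients multiplied by
$$\exp\Big(2L\Big[e^{s_S}-1-\sum_{i\in S}(e^{s_i}-1)\Big]\Big).$$
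The square bracket has no terms of degree below two. Thus, in every factor, a coefficient of total degree $k$ has weight at most $k$. ∎

In particular, $\Delta X_N=(D_N-\mathbb E[D_N\mid\mathcal F_N])/(N+1)$ gives
$$(N+1)^2\,\mathbb E[(\Delta X_N)^2\mid\mathcal F_N]=(\log\Pi_N)''(0)=2\log N+V(\mathbf M_N)+O(1/N), \tag{10}$$
where $V(y)=2y_2-y_1^2+2\gamma+2-2\pi^2/3$ and the error is deterministic.

### The expansion

For a smooth function $g$ with bounded derivatives of all orders $\ge0$, define two pairings, linear in the polynomial, by
$$\langle z^aL^lQ(y),g\rangle_N=\log^lN\ \mathbb E[Q(\mathbf M_N)g^{(a)}(X_N)],$$
$$[z^aL^lQ(y),g]_N=\log^lN\ \mathbb E[Q(\mathbf M_\infty)g^{(a)}(Y)].$$
If $I$ is a closed half-line or $\mathbb R$, let $\sigma(I)=\sup_{1\le j\le\infty}\mathbb P(X_j\in I)$.

**Proposition 8.** Let $Q(y)$ have weight at most $\nu$. There are polynomials $Q_0=Q,Q_1,Q_2,\dots$, with $Q_r$ of type $(\nu,2r)$, such that for each $m\ge0$
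$$\Big|\langle Q,g\rangle_N-\sum_{r=0}^mN^{-r}[Q_r,g]_N\Big|\le C\,\frac{(p\log N)^B}{N^{m+1}}\,\|g\|_{C^{2m+2}}\,\sigma(I)^{1-1/p}$$
whenever $N\ge2$, $p\ge2$ and $g$ vanishes outside $I$. The constants depend only on $Q$ and $m$. The coefficient of $z^{2r}$ in $Q_r$ is $(-L)^rQ/r!$ plus lower powers of $L$.

*Proof.* We use induction on $m$, simultaneously for all $Q$. Write $u_N=\langle Q,g\rangle_N$. Let $\mathcal E_j$ denote any quantity that is
$$O\big(N^{-j}(p\log N)^B\|g\|_{C^{2m+2}}\,\sigma(I)^{1-1/p}\big).$$

Apply Taylor's formula of order $m+1$ to $G(y)=Q(y)g(y_1)$ between $\mathbf M_N$ and $\mathbf M_{N+1}$. Only finitely many coordinates occur. The remainder is at most
$$C\|g\|_{C^{m+2}}\,|\Delta\mathbf M_N|^{m+2}\,(1+|\mathbf M_N|+|\mathbf M_{N+1}|)^\nu .$$
It vanishes unless $X_N\in I$ or $X_{N+1}\in I$, because the complement of $I$ is open and convex. By (6) and (9), its expectation is $\mathcal E_{m+2}$.

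The first-order Taylor term has mean zero. A derivative $\partial_{k_1}\cdots\partial_{k_j}G$ is a sum of terms $g^{(a)}(y_1)Q'(y)$, with $a\le j$ and $Q'$ of weight at most $\nu+a-\sum k_i$. Apply Lemma 7 and expand its regular coefficients in powers of $1/N$. This gives
$$u_{N+1}-u_N=\sum_{j=2}^{m+1}N^{-j}\langle A_j,g\rangle_N+\mathcal E_{m+2}, \tag{11}$$
where $A_j$ has type $(\nu,j)$ and depends only on $Q$ and $j$. For $m=0$ the sum is empty.

To each monomial $z^aL^lQ'$ of $A_j$ apply the induction hypothesis of order $m+1-j<m$, with test function $g^{(a)}$. This uses at most $j+2(m+1-j)+2\le2m+2$ derivatives of $g$. The resulting term $z^aL^lQ'_{r'}$ carries the power $N^{-r-1}$, where $r=j-1+r'$. Its weight is at most $\nu$, and its degree in $z$ is at most $j+2r'\le2r$. Hence
$$u_{N+1}-u_N=\sum_{r=1}^mN^{-r-1}[\tilde A_r,g]_N+\mathcal E_{m+2}, \tag{12}$$
where $\tilde A_r$ has type $(\nu,2r)$ and does not depend on $m$ or $g$.

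Sum (12) from $N$ to infinity, using $u_N\to\mathbb E[Q(\mathbf M_\infty)g(Y)]$. Euler–Maclaurin summation gives complete expansions
$$\sum_{j\ge N}j^{-r-1}\log^lj\ \sim\ \sum_{s\ge r}N^{-s}p_s(\log N),$$
where $\deg p_s\le l$ and $p_r$ has leading term $L^l/r$. This defines $Q_1,\dots,Q_m$, of the required types, and gives the error $\mathcal E_{m+1}$.

Finally, degree $2r$ in $z$ can arise in $\tilde A_r$ only from $j=a=2$. By (10), the coefficient of $z^2$ in $A_2$ is $(L+V/2)Q$. By induction, the coefficient of $z^{2r}$ in $\tilde A_r$ has leading term $L(-L)^{r-1}Q/(r-1)!$. Passing to $Q_r$ multiplies this by $-1/r$. ∎

## 4. Proof of Theorem 1

Take $Q=1$. Since $Q_r$ has type $(0,2r)$, we can write $Q_r=\sum_{l=0}^rL^lP_{r,l}(z,y)$, and Proposition 8 gives $P_{r,r}=(-1)^rz^{2r}/r!$. For example, $Q_1=-z^2(L+1+V/2)$. Define
$$\hat f_{r,l}(t)=\mathbb E\big[e^{itY}P_{r,l}(it,\mathbf M_\infty)\big].$$

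**Step 1: the functions $\hat f_{r,l}$ decay exponentially.** Put
$$S_N(t)=\sum_{0\le l\le r\le m}N^{-r}\log^lN\,\hat f_{r,l}(t).$$
Proposition 8 with $g(y)=e^{ity}$, together with Lemma 5, gives
$$|S_N(t)|\le Ce^{-c|t|}+C(1+|t|)^{2m+2}N^{-m-1/2}\qquad(|t|\le\pi N).$$

The sequences $j\mapsto2^{-rj}j^l$, $0\le l\le r\le m$, form a basis of the solutions of a linear recurrence with constant coefficients, of some order $d$. So $d$ consecutive values determine the coefficients of any linear combination. Undoing a shift by $j\ge1$ costs a factor $O(2^{mj}j^m)$. Therefore
$$|\hat f_{r,l}(t)|\le C\,2^{mj}j^m\max_{0\le i<d}|S_{2^{j+i}}(t)|.$$
For large $|t|$ choose $j$ with $2^j\asymp e^{c|t|/(m+1)}$. The right side is then $O(|t|^B2^{-j/2})$, which decays exponentially.

Consequently $f_{r,l}(x)=\frac1{2\pi}\int e^{-itx}\hat f_{r,l}(t)\,dt$ is real-analytic, and $f_{r,r}=(-1)^rf^{(2r)}/r!$.

**Step 2: bounds on the coefficients.** By Fubini's theorem and Lemma 6(a),
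$$[P_{r,l},g_{x,q}^{(j)}]_N=(-1)^jf_{r,l}^{(j)}(x)+O(e^{-cq^{1/3}}). \tag{13}$$
By (6), (9) and the support property of $g_{x,q}$, the left side is $O(q^BT(x)\Lambda(x)^B)$. Taking $q=(A\Lambda(x))^3$ with $A$ large gives
$$|f^{(j)}_{r,l}(x)|\le C\,T(x)\Lambda(x)^B. \tag{14}$$
In particular $|\Lambda'|=f/T\le C\Lambda^B$ away from the median. So there is $\delta(x)=c\Lambda(x)^{-B}\le1$ such that
$$|\Lambda(y)-\Lambda(x)|\le1\qquad\text{for }|y-x|\le\delta(x). \tag{15}$$

**Step 3: a uniform tail bound.** Suppose $I_x=[x,\infty)$; the other case is symmetric. Write $\delta=\delta(x)$. Since $X_j=\mathbb E[Y\mid\mathcal F_j]$ and $x$ is at least the median,
$$\mathbb P(X_j\ge x)\le\delta^{-1}\mathbb E(Y-x+\delta)_+\le\delta^{-1}\mathbb E\big[C+|Y|;\,Y\ge x-\delta\big].$$
By (15), $\mathbb P(Y\ge x-\delta)\le CT(x)$. Thus (6) gives
$$\sigma(I_x)\le C\,T(x)\Lambda(x)^B. \tag{16}$$

**Step 4: the expansion with $T$ in place of $f$.** Let $x\in\mathbb L_N$ and $q=A^3(\Lambda(x)+\log N)^3$. Choose $A$ so large that the errors in Lemma 6(b) and (13) are $O(T(x)N^{-m-2})$.

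Suppose $q\le\sqrt N$. Apply Proposition 8 at order $m+1$, with $g=g_{x,q}$ and $p=\Lambda(x)$. Together with Lemma 6(b), (13) and (16), this gives the expansion through order $m+1$ with error
$$O\big(N^{-m-2}(\log N)^B\,T(x)\Lambda(x)^B\big).$$
By (14), the terms of order $m+1$ are $O(\eta^{m+1}T\Lambda^B)$. So the error in Theorem 1 is $O(\eta^{m+1}T\Lambda^B)$.

If $q>\sqrt N$, then $N\le C\Lambda(x)^6$. The same bound now follows directly from (14) and (16), after increasing $B$.

**Step 5: comparing $T$ and $f$.** It remains to show that
$$f(x)\ge c\,T(x)/\Lambda(x). \tag{17}$$
Condition on $Y',Y''$ in (1). The function $h(u)=uY'+(1-u)Y''+\tau(u)$ is convex. The event
$$E=\{\min h<x<\max(Y',Y'')\}$$
has probability at least $F(x)-F(x)^2\ge T(x)/2$. Put $S=|Y'-Y''|+4$.

On $E$, suppose by symmetry that $Y'>x$. Then $h(1)>x+1$, so there is $u\in(0,1)$ with $h(u)=x$ and $h'(u)>0$. We have
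$$1<h(1)-h(u)\le S\sqrt{1-u},$$
and hence
$$h'(u)=Y'-Y''+2\log\frac u{1-u}\le S+4\log S\le5S.$$
Fatou's lemma, applied to $\varepsilon^{-1}\mathbb P(x<h(U)<x+\varepsilon\mid Y',Y'')$, gives $f(x)\ge\mathbb E[(5S)^{-1};E]$. Since $\mathbb Ee^S<\infty$, we have $\mathbb P(S>C\Lambda(x))\le T(x)/4$ for large $C$. This proves (17), and with it Theorem 1. ∎

## 5. Proof of Theorem 2

By (17) and the substitution $s=T(y)$,
$$\int_{I_x}T\Lambda^B\le C\int_0^{T(x)}(2-\log s)^{B+1}\,ds\le C\,T(x)\Lambda(x)^{B+1}. \tag{18}$$
If $h$ is absolutely continuous and $h,h'$ are integrable, then
$$\Big|\frac1N\sum_{y\in I_x\cap\mathbb L_N}h(y)-\int_{I_x}h\Big|\le\frac1N\int_{I_x}|h'|, \tag{19}$$
whether or not the endpoint is included in the sum. Theorem 1 with $m=1$ and (14) give
$$N\,\mathbb P(X_N=y)=f(y)-\eta f''(y)+O\big(T(y)\Lambda(y)^B/N\big)\qquad(y\in\mathbb L_N).$$
Sum this over $I_x$. Apply (19) to $f$, $f''$ and $T\Lambda^B$, and bound the errors by (14) and (18). This proves (4). Since $T\Lambda^B$ is bounded, the formula for $d_K$ follows.

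Let $F_N$ be the distribution function of $X_N$ and put $\chi_N(x)=F_N^{-1}(F(x))$. The quantile coupling is optimal, so $\ell_p(X_N,Y)=\|\chi_N(Y)-Y\|_p$. For fixed $x$ and $s$, (4) gives
$$F_N(x+\eta s)-F(x)=\eta\big(sf(x)-f'(x)\big)+o(\eta).$$
Therefore $(\chi_N(x)-x)/\eta\to f'(x)/f(x)$.

For domination, let $|y-x|\le\delta(x)$. By (4), (14), (15) and (17),
$$f(y)\ge c\,T(x)/\Lambda(x),\qquad|F_N(y)-F(y)|\le C\eta\,T(x)\Lambda(x)^B.$$
Put $d=C'\eta\Lambda(x)^{B+1}$ with $C'$ large. If $d\le\delta(x)$, then $F_N(x-d)<F(x)<F_N(x+d)$, and so $|\chi_N(x)-x|\le d$. For small $c$ and large $N$, the condition $d\le\delta(x)$ holds whenever $\Lambda(x)\le N^c$.

The variable $T(Y)$ is uniform on $(0,\frac12)$, so $\Lambda(Y)$ has an exponential tail. Dominated convergence therefore applies on $\{\Lambda(Y)\le N^c\}$. By Cauchy–Schwarz and (9), the complement contributes $O(e^{-N^c/2})$ to $\mathbb E|\chi_N(Y)-Y|^p$.

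The limiting constant is finite because $|f'/f|\le C\Lambda^B$. It is positive because $f'\not\equiv0$. ∎

## 6. Proofs of Theorem 3 and Corollary 4

### The right tail

We divide $f$ by the Knessl–Szpankowski prediction and show that the ratio is almost harmonic for a random walk. A maximum principle and mixing then force the ratio to converge. Fill and Hung [3] used comparison functions in a related way for $\psi$.

For large $x$ put
$$W(x)=xw-J(w)+w^2+\alpha w+\log w+\tfrac12\log\big(x(1-1/w)\big),\qquad\Phi=e^{-W},\qquad R=f/\Phi.$$
We must show that $R$ has a finite positive limit. The symbol $\tilde O$ hides fixed powers of $w\sim\log x$.

With $a=w/(w-1)$ we have $w'=a/x$ and $J'(w)=x$. Hence
$$W'=w+\frac bx,\qquad W''=\frac ax+\tilde O(x^{-2}),\qquad W'''=\tilde O(x^{-2}), \tag{20}$$
where
$$b=a\Big(2w+\alpha+\frac1w+\frac1{2w(w-1)}\Big)+\frac12 .$$
By symmetry, the pointwise density form of (1), proved in [4, Theorem 4.1], reads
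$$f(x)=2\int_0^{1/2}\mathbb Ef(y)\,\frac{du}{1-u},\qquad y=\frac{x-\tau(u)-uY}{1-u}. \tag{21}$$
We use the variable $v=uwx$.

**Step 1: truncation.** For large $x$, all real $y$ and all $t\in[w/2,w]$,
$$f(y)\le x^B\exp\big(-ty+J(t)-t^2\big). \tag{22}$$
Indeed, (14) gives $f(y)\le C\varepsilon^{-B}T(y)^{1-\varepsilon}$ with $\varepsilon=x^{-2}$. Now use $T(y)\le e^{-sy}\psi(s)$ with $s=t/(1-\varepsilon)$, together with $\psi\ge1$ and (2). In particular, $R(x)\le x^B$.

For $y$ as in (21), take $t=w(1-u)$. Since $J'\ge x/e$ on $[w-1,w]$, we have $J(w)-J(t)\ge\min(v,x)/e$. Also $w^2-t^2\le2w^2u=o(\min(v,x))$ and $\tau\le1$. Thus
$$f(y)\le x^B\Phi(x)\exp\big(wuY-\min(v,x)/3\big).$$
We have $\psi(wu)=O(1)$ if $v\le x$. Otherwise $\psi(wu)\le\psi(w/2)=e^{O(\sqrt x)}$, by (2). So the region $v>w^2$ contributes $O(x^{-2})\Phi(x)$ to (21).

The same holds for the region $v\le w^2$, $|Y|>w^2$, because $\mathbb E[e^{|Y|};|Y|>w^2]=O(e^{-w^2})$. Since $2/(wx)=e^{-w}$, we obtain
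$$R(x)=\mathcal KR(x)+e(x),\qquad0\le e(x)\le Cx^{-2}. \tag{23}$$
Here $\mathcal Kh(x)=\int h\,dk_x$, and $k_x$ is the image under $(v,Y)\mapsto y$ of the positive measure
$$\frac{e^{-w}}{1-u}\,\frac{\Phi(y)}{\Phi(x)}\,\mathbf 1\{0<v\le w^2,\ |Y|\le w^2\}\,dv\,d\mathbb P. \tag{24}$$

**Step 2: the kernel.** Use $\log u=\log v-w-\log2$. Uniformly on the region in (24),
$$y-x=\xi+\frac\zeta x+\tilde O(x^{-2}),$$
where
$$\xi=\frac vw-1,\qquad\zeta=\frac{v^2}{w^2}+\frac vw\big(1-Y-2\log v+2w+2\log2\big).$$
By (20), the density in (24) equals
$$e^{-v}\Big[1-\frac1x\Big(w\zeta+b\xi+\frac a2\xi^2-\frac vw\Big)+\tilde O(x^{-2})\Big].$$

Let $v$ be standard exponential and independent of $Y$. Using $\mathbb E[v\log v]=1-\gamma$ and $\mathbb EY=0$, we get
$$\mathbb E[w\zeta]=2w+\alpha+\frac2w,\qquad\mathbb E\xi=-\frac1a,\qquad\mathbb E\xi^2=\frac1{a^2}+\frac1{w^2}.$$
The coefficient of $-1/x$ therefore has mean
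$$2w+\alpha+\frac1w-\frac ba+\frac1{2a}+\frac1{2w(w-1)}=0.$$
The truncation changes these integrals by less than any power of $1/x$. So $k_x$ is supported in $[x-2,x+w]$, and
$$k_x(\mathbb R)=1+\tilde O(x^{-2}),\qquad\int(y-x)\,k_x(dy)=-1+o(1). \tag{25}$$

We also need a total variation estimate. Differentiation gives
$$\frac{\partial y}{\partial u}=\frac{y-Y-2\log(u/(1-u))}{1-u}.$$
Put $\tilde v=w(y-x+1)$. For $1/x\le v\le w^2$ we have $\tilde v=v+\tilde O(1/x)$ and $\partial\tilde v/\partial v=1+\tilde O(1/x)$. The region $v<1/x$ has mass $O(1/x)$. Changing variables gives, with $E$ standard exponential,
$$\big\|k_x-\mathcal L(x-1+E/w)\big\|_{TV}=\tilde O(1/x). \tag{26}$$

**Step 3: a maximum principle.** By (25), for fixed $s\ne0$ the operator $\mathcal K$ sends $x^s$ to $x^s-(s+o(1))x^{s-1}$. Fix $B>0$ with $R=O(x^B)$ and put
$$H=x^{B+1},\qquad h_-=1+x^{-1/2},\qquad h_+=1-x^{-1/2}.$$
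Using the mass estimate in (25) for the constant terms, we find for large $x$ that
$$\mathcal KH<H,\qquad\mathcal Kh_-\ge h_-,\qquad\mathcal Kh_+\le h_+-\tfrac13x^{-3/2}.$$

Let $x_1$ be large and $D=[x_1-2,x_1]$. Suppose $G$ is continuous on $[x_1-2,\infty)$, is $O(x^B)$, is nonpositive on $D$, and satisfies $G\le\mathcal KG$ on $(x_1,\infty)$. Then $G\le0$ everywhere. Otherwise $G/H$ would attain a positive maximum $\lambda$ at some $x>x_1$, giving
$$G(x)\le\lambda\,\mathcal KH(x)<\lambda H(x)=G(x).$$

By (23), this principle applies to $G=h_-\min_D(R/h_-)-R$. Since $f>0$, it shows that $R\ge c>0$ eventually.

It then also applies to $G=R-h_+\max_D(R/h_+)$ for all sufficiently large $x_1$, because $e(x)\le cx^{-3/2}/3$ eventually. Hence $R$ is bounded, and as $x_1\to\infty$,
$$\min_DR-o(1)\le\liminf_{x\to\infty}R(x)\le\limsup_{x\to\infty}R(x)\le\max_DR+o(1). \tag{27}$$

**Step 4: mixing.** Let $j=\lfloor x_1^{1/3}\rfloor$ and $w_1=w(x_1)$. Iterate (23) $j$ times, starting from $x\in D$. All points reached lie within $O(jw_1)$ of $x_1$, and at these points $w=w_1+\tilde O(j/x_1)$.

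By (26), replacing one step by $-1+E/w_1$ costs $\tilde O(j/x_1)$ in total variation. Since $R$ is bounded,
$$R(x)=\mathbb E\,R(x-j+G_j/w_1)+\tilde O(j^2/x_1),$$
where $G_j$ is a sum of $j$ independent standard exponentials.

The density of $G_j$ is unimodal with maximum $O(j^{-1/2})$. A shift by at most $2w_1$ therefore changes its law by $O(w_1/\sqrt j)$ in total variation. It follows that $\max_DR-\min_DR\to0$.

By (27), $R$ converges to some $C_*\in(0,\infty)$. This is the first formula in (5). The second follows by integration, since $(\Phi/w)'\sim-\Phi$.

### The left tail

We use Janson's recursion [8], with tolerances that shrink from step to step. Put $\beta=2\log2-1$, so that $\min\tau=-\beta$ and $e^{\Gamma\beta}=2$. For $0<\varepsilon\le1$ we have $\mathbb P(\tau(U)\le-\beta+\varepsilon)\ge c\varepsilon$. Thus (1) gives
$$F(-x-\beta+\varepsilon)\ge c\varepsilon F(-x)^2.$$

Let $x_0=0$, $x_{j+1}=x_j+\beta-2^{-j}$ and $\lambda_j=-\log F(-x_j)$. Then $\lambda_{j+1}\le2\lambda_j+C(j+1)$, so $\lambda_j=O(2^j)$. Since $x_j\ge j\beta-2$, we get $F(-x)\ge\exp(-Ce^{\Gamma x})$. The matching upper bound is in (3).

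By (14) and (17), the same two-sided estimate holds for $f$, and the upper bound holds for all derivatives.

For the remaining lower bounds, choose a constant $h$ so large that $F(-x-h)=o(F(-x))$. The $j$th backward difference of $F$ at $-x$, with step $h$, is then asymptotic to $F(-x)$. It is also at most $h^j\sup_{y\le-x}|F^{(j)}(y)|$. This completes the proof of Theorem 3. ∎

### Proof of Corollary 4

By Theorem 3, $\Lambda(x)=O(n^{2c})$ on $[-c\log n,\,n^c]$. By Theorem 1, (4) and (14), the three ratios are $1+O(\eta\Lambda(x)^B)$. This is $1+O(n^{-1/2})$ if $c$ is small. The last two assertions follow from Theorem 3 and $\mu_n/N=2\log n+O(1)$. ∎
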